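# Deterministic particle approximation of the heat and porous medium equations in the full moderate regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** The blob method approximates $\partial_t\rho=\Delta\rho^m+\operatorname{div}(\rho\nabla V)$ by $N$ deterministic particles interacting at range $\varepsilon$. We prove that it converges, with a Wasserstein error bound, whenever $\varepsilon\to0$ and $N\varepsilon^d\to\infty$. This holds in every dimension, for every $m\ge1$, and for all initial configurations outside a set of exponentially small measure. No noise is added and no regularity of $\rho$ is assumed. For the heat equation we show that $N\varepsilon^d\to\infty$ is also necessary. For $N=\infty$ we obtain the nonlocal-to-local rate $O(\varepsilon)$ in every dimension, and show that it is optimal for $m>1$.

## 1. Introduction

### 1.1 The problem

Fix $d\ge1$, $m\ge1$, and $V\in C^2(\mathbb R^d)$ with bounded Hessian. Write $M_2$ for the second moment and $\mathcal P_2$ for the probability measures with $M_2<\infty$. For $\rho_0\in\mathcal P_2$, let $\rho_t$ be the Wasserstein gradient-flow solution of

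$$\partial_t\rho=\Delta\rho^m+\operatorname{div}(\rho\nabla V).\tag{1}$$

Let $f(a)=a^m/(m-1)$ if $m>1$, and $f(a)=a\log a$ if $m=1$. In both cases $f''(a)=ma^{m-2}$.

**Kernel.** Throughout, $\omega(z)=k(|z|^2/2)$ is a probability density with $k=h^2$, where $h\in C^2([0,\infty))$ is nonnegative and nonincreasing, and $|h|+|h'|+|h''|\le Ce^{-c\sqrt s}$. The Gaussian and the standard compactly supported mollifier are examples. For any kernel we write $\omega_\varepsilon=\varepsilon^{-d}\omega(\cdot/\varepsilon)$.

For a measure $\mu$, set

$$\sigma=\omega_\varepsilon*\mu,\qquad q=f''(\sigma)\nabla\sigma,\qquad v[\mu]=-\omega_\varepsilon*q,\qquad D(\mu)=\int f''(\sigma)|\nabla\sigma|^2 .$$

Expressions containing $f''(\sigma)$ are zero where $\sigma=0$. The *blob method* is the system

$$\dot x_i=v[\mu_t](x_i)-\nabla V(x_i),\qquad \mu_t=\frac1N\sum_{i=1}^N\delta_{x_i(t)}.\tag{2}$$

Its empirical measure solves

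$$\partial_t\mu+\operatorname{div}\big(\mu\,(v[\mu]-\nabla V)\big)=0.\tag{3}$$

A *solution* of (3) means a $W_2$-continuous distributional solution.

A particle has about $n:=N\varepsilon^d$ neighbours. The problem is whether (2) converges to (1) throughout the *moderate regime* $\varepsilon\to0$, $n\to\infty$. This is the regime relevant to computation. For instance, the simulations of a related scheme in [11] take $\varepsilon$ proportional to the $0.99$ power of the particle spacing.

### 1.2 Best previous results

**Deterministic particles.** Oelschläger [19] treated the moderate regime for $m=2$, as long as the limit is smooth and positive. For general $m>1$, Carrillo, Esposito and Wu [8] need $\varepsilon^{2+d(m-1)}\log N\to\infty$, so $N$ is exponentially large.

Nonlocal approximations of the heat equation were justified in [7, 10], and the particle estimates in [7] again need exponentially many particles. Agazzi, Bruno, Pasqualotto and Rigollet [1] reach $N\varepsilon\to\infty$ for a different scheme for the heat equation, on the circle and with smooth positive data.

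**Particles with noise.** Kim and Park [16] recently covered the moderate regime for $m\ge2$ after adding Brownian motions to (2). They obtain a rate for fixed positive noise and regular positive data. They reach (1) qualitatively, along suitably chosen sequences of vanishing noise strengths and initial data. They also treat $m=\infty$ and nonradial kernels, which we do not.

**The case $N=\infty$.** Rates for the convergence of (3) to (1) were known for $m=2$. Amassad and Zhou [2] give an algebraic rate in general dimension. In dimension one, with the exponential kernel, the rate $\sqrt\varepsilon$ of [6] was improved to $\varepsilon$ in [9].

To my knowledge, convergence of (2) under any polynomial relation between $N$ and $1/\varepsilon$ was open in dimensions $d\ge2$ for $m\neq2$. It was also open there for $m=2$ with general compactly supported data.

### 1.3 New results

Fix $T>0$. Put $\alpha(n)=1/n$ if $m\ge2$. If $1\le m<2$, put

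$$\alpha(n)=\inf_{R\ge1}\Big\{\frac{R^{d(2-m)}}{n}+n^{1-m}\sup_{t\le T}\rho_t(\{|x|\ge R\})\Big\}.$$

By Chebyshev's inequality, $\alpha(n)\le Cn^{-2/(d+2)}$ for $n\ge1$ in all cases.

**Theorem 1.** There is a constant $C$, depending only on $d,m,\omega,V,T$ and an upper bound for $M_2(\rho_0)$, with the following property. Let $\varepsilon\le1/C$, $N\varepsilon^d\ge C$ and $K\ge1$. There is a set $\mathcal N\subset\mathbb R^{dN}$, independent of $\rho_0$ and of Lebesgue measure at most $e^{-NK}$, such that every solution of (2) starting outside $\mathcal N$ satisfies

$$\sup_{t\le T}W_2^2(\mu_t,\rho_t)\le C\Big(W_2^2(\mu_0,\rho_0)+K\varepsilon^2+\alpha(N\varepsilon^d)\Big).$$

Some exceptional set is needed: if $V=0$ and all particles coincide, they never move.

**Corollary 2.** Let $\varepsilon=\varepsilon_N\to0$ and $N\varepsilon^d\to\infty$.

(a) Let the initial positions be the first $N$ terms of an i.i.d. sequence with density $\rho_0\in\mathcal P_2$, where $\int\rho_0\log^+\rho_0<\infty$. Then $\sup_{t\le T}W_2(\mu_t,\rho_t)\to0$ almost surely.

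(b) Suppose also that $V=0$ and that $\rho_0$ is bounded with compact support. If $m>1$, then for large $N$, with probability at least $1-e^{-N}$,

$$\sup_{t\le T}W_2(\mu_t,\rho_t)\le C\big(W_2(\mu_0,\rho_0)+\varepsilon+(N\varepsilon^d)^{-1/2}\big).$$

If $m=1$, the last term is multiplied by $\log^{d/4}(N\varepsilon^d)$.

(c) Let $\rho_0\in\mathcal P_2$ be arbitrary, and take any configurations whose empirical measures converge to $\rho_0$ in $W_2$. Perturb each initial point independently and uniformly in a cube of side $e^{-1/\varepsilon}$. Then $\sup_{t\le T}W_2(\mu_t,\rho_t)\to0$ almost surely.

For $m>1$ and $\varepsilon=N^{-1/(d+2)}$, the error in (b) is bounded by a multiple of the initial sampling error plus $N^{-1/(d+2)}$.

**Theorem 3.** Let $\rho_0\in\mathcal P_2$ have finite entropy. If $m=1$, assume also that $\omega(z)\ge ce^{-C|z|^2}$. For small $\varepsilon$, every solution of (3) with $\mu_0=\rho_0$ satisfies

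$$\sup_{t\le T}W_2(\mu_t,\rho_t)\le C\varepsilon .$$

The constant depends on $\rho_0$ only through upper bounds for $M_2(\rho_0)$ and $\int\rho_0\log\rho_0$.

**Theorem 4 (optimality).** Let $V=0$.

(a) Let $m=1$, with i.i.d. initial positions drawn from a bounded density $\rho_0\in\mathcal P_2$. If $\liminf N\varepsilon_N^d<\infty$, there is a time $t$ at which $W_2(\mu_t,\rho_t)$ does not tend to zero in probability.

(b) Let $m>1$. There are uniformly bounded initial densities $\rho_0^\varepsilon$, supported in a fixed cube, for which the solutions of (1) and (3) satisfy $\sup_{t\le T}W_2(\mu_t,\rho_t)\ge c\varepsilon$ for all small $\varepsilon$.

I do not claim that the term $(N\varepsilon^d)^{-1/2}$ is sharp. The results concern equal particle weights, and they do not decide whether a particular unperturbed grid is exceptional.

### 1.4 Method and credit

The starting point is the treatment of the Brinkman-to-Darcy limit by David, Jacobs and Kim [13]. They follow a whole family of convex energies along a nonlocal flow and find a hidden dissipation in the compression term. They then replace the nonlocal flux by an exact derivative. The replacement is accurate on a good set, and the dissipation pays for the bad set.

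An empirical measure has no density, so we apply this idea in configuration space $\mathbb R^{dN}$ (Section 2). One member of the resulting family, the entropy, is familiar. See Lions and Mas-Gallic [17] for $N=\infty$, and [4, 16] for joint laws of particles. We use a different member, the volume.

The main new step is Section 3. We write the mollified flux as the divergence of a stress that is close to the pressure and is *nonnegative everywhere*. The construction uses Irving–Kirkwood stresses [15] and an auxiliary variable suggested by work on the Kneser–Poulsen problem [12]. Nonnegativity lets the McCann–Otto contraction argument [18, 20] absorb the error without any regularity of $\rho$ (Section 4).

### 1.5 Standard facts

**(F1)** [3, §11.2] The gradient flow $\rho_t$ is the unique $W_2$-continuous distributional solution of (1) with $\rho_t^m\in W^{1,1}$ for a.e. $t$ and $\int|\nabla\rho_t^m|^2/\rho_t\in L^1_{\rm loc}(0,\infty)$. Moreover, $\sup_{t\le T}M_2(\rho_t)\le C(1+M_2(\rho_0))$.

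**(F2)** [18; 21, Chapters 2 and 4] Let $u,\rho\in\mathcal P_2$ be densities. The optimal map from $u$ to $\rho$ is $\nabla\varphi$ with $\varphi$ convex, and its inverse is $\nabla\varphi^*$. At $u$-almost every point, the Alexandrov Hessian $A=D^2\varphi$ is positive definite, $u=\rho(\nabla\varphi)\det A$, and $D^2\varphi^*(\nabla\varphi)=A^{-1}$.

**(F3)** [3, §§8.3–8.5] Suppose densities $u_t,\rho_t\in\mathcal P_2$ solve continuity equations with fluxes $j,j'$ whose kinetic energies are locally integrable in time. Then $W_2^2(u_t,\rho_t)$ is locally absolutely continuous, and for a.e. $t$,

$$\frac12\frac d{dt}W_2^2(u_t,\rho_t)\le\int(x-\nabla\varphi)\cdot j+\int(y-\nabla\varphi^*)\cdot j'.$$

**(F4)** [5] Every log-concave probability density on $\mathbb R^d$ satisfies a Poincaré inequality.

We also record an elementary bound. Put $\gamma=4|\nabla\sqrt\omega|^2$. It is continuous, decays exponentially, vanishes where $\omega$ does, and satisfies $|\nabla\omega|^2=\omega\gamma$. By Cauchy–Schwarz, $|\nabla\sigma|^2\le\varepsilon^{-2}\sigma\,(\gamma_\varepsilon*\mu)$. Hence $\sqrt\sigma$ is Lipschitz, and for every probability measure $\mu$,

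$$\int|v[\mu]|^2d\mu\le\int\sigma|q|^2\le m\|\sigma\|_\infty^{m-1}D(\mu)\le C_\varepsilon.\tag{4}$$

In particular, the integral defining $v[\mu]$ converges absolutely $\mu$-a.e.

## 2. Energy evolution in configuration space

Write (2) as $\dot X=\mathbf v(X)$, and let $\mu$ be the empirical measure of $X\in\mathbb R^{dN}$. Put $\omega_i=\omega_\varepsilon(\cdot-x_i)$ and $\gamma_i=\gamma_\varepsilon(\cdot-x_i)$. Define the self-interaction

$$S(X)=\frac1{N^2}\sum_i\int f''(\sigma)|\nabla\omega_i|^2 .$$

**Lemma 5.** The field $\mathbf v$ is $C^1$ with bounded derivative, and

$$\operatorname{div}\mathbf v=N\Big(D(\mu)-S-\int\Delta V\,d\mu\Big).$$

*Proof.* For $0<\delta\le1$, let

$$v_i^\delta=-\int f''(\sigma+\delta)\,\omega_i\nabla\sigma=\int f'(\sigma+\delta)\nabla\omega_i .$$

Differentiating and integrating by parts gives

$$D_{x_j}v_i^\delta=\int f''(\sigma+\delta)\,\nabla\omega_i\otimes\Big(\mathbf 1_{i=j}\nabla\sigma-\frac1N\nabla\omega_j\Big).$$

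With constants depending on $N$ and $\varepsilon$, we have $\omega_l\le C\sigma$, $|\nabla\omega_l|\le C\sqrt{\sigma\gamma_l}$ and $\sigma f''(\sigma+\delta)\le C$. So both integrands containing $f''$ are bounded by $C\sum_l(\omega_l+\gamma_l)$.

This bound vanishes where $\sigma=0$, so the integrands with $\delta=0$ are continuous in $X$. By dominated convergence, $v_i^\delta$ and its derivatives converge boundedly to continuous limits. Thus $v[\mu](x_i)$ is $C^1$ in $X$, and the formula holds with $\delta=0$. Taking the trace proves the lemma. ∎

If a density $F_t$ on $\mathbb R^{dN}$ is transported by $\mathbf v$, Lemma 5 gives the analogue of the energy evolution equations of [13]:

$$\frac d{dt}\int e(F)+N\int\big(Fe'(F)-e(F)\big)D=N\int\big(Fe'(F)-e(F)\big)\Big(S+\int\Delta V\,d\mu\Big).$$

The weight $Fe'(F)-e(F)$ is nonnegative for every convex $e$ with $e(0)=0$. The choice $e(F)=-F^\vartheta$ with $\vartheta\downarrow0$ describes the evolution of volume. We need only this endpoint, and we prove its consequence directly.

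**Lemma 6.** Outside a set $\mathcal N$ of initial configurations of measure at most $e^{-NK}$,

$$\int_0^TD(\mu_t)\,dt\le K+\pi M_2(\mu_T)+T\|\Delta V\|_\infty+\int_0^TS\,dt .$$

*Proof.* The flow map $\Phi_T$ is a $C^1$ diffeomorphism with Jacobian $J_T=\exp\int_0^T\operatorname{div}\mathbf v(\Phi_t)\,dt$. Hence

$$\int_{\mathbb R^{dN}}e^{-\pi|\Phi_T(X)|^2}J_T(X)\,dX=1 .$$

Since $|\Phi_T|^2=NM_2(\mu_T)$, the integrand exceeds $e^{NK}$ wherever the stated inequality fails. ∎

**Lemma 7.** If $m\ge2$, then $\varepsilon^2S\le Cn^{-1}(1+\int\sigma^m)$. If $1\le m<2$, then for every $R>0$,

$$\varepsilon^2S\le C\frac{R^{d(2-m)}}n+Cn^{1-m}\int_{|y|\ge R}\gamma_\varepsilon*\mu .$$

*Proof.* We have

$$\varepsilon^2S=m\int\sigma^{m-2}\sum_i\frac{\omega_i}N\frac{\gamma_i}N .$$

Since $\gamma_i/N\le C/n$, the integrand is at most $C\sigma^{m-1}/n$. For $m\ge2$, use $\sigma^{m-1}\le\sigma+\sigma^m$.

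For $m<2$, Hölder's inequality gives $\int_{|y|<R}\sigma^{m-1}\le CR^{d(2-m)}$. On $\{|y|\ge R\}$, use instead $\sigma^{m-2}\omega_i/N\le(\omega_i/N)^{m-1}\le Cn^{1-m}$. ∎

In the moderate regime these lemmas do not keep $\int_0^TD$ bounded. They will only show that $\varepsilon^2\int_0^TD$ is small. The next two sections prove that this suffices.

## 3. A nonnegative stress

For a matrix field, write $(\operatorname{div}\Sigma)_i=\partial_j\Sigma_{ij}$, with summation over repeated indices.

**Proposition 8.** There are a constant $C$ and a smooth, positive, even, exponentially decaying probability density $\kappa$, both depending only on $d,m,\omega$, with the following property. Given $\varepsilon>0$ and a nonzero finite measure $\mu\ge0$, set

$$u=\kappa_\varepsilon*\mu,\qquad Q=\kappa_\varepsilon*\sigma^m,\qquad \theta=\varepsilon\Big(\frac{\kappa_\varepsilon*|\nabla\sigma^{m/2}|^2}{Q}\Big)^{1/2}.$$

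Then there is a smooth matrix field $\Sigma$ such that

$$\kappa_\varepsilon*(v[\mu]\mu)=-\operatorname{div}\Sigma,\qquad \Sigma+\Sigma^{\mathsf T}\ge0,\qquad |\Sigma-QI|+|u^m-Q|\le C\theta Q.\tag{5}$$

The definitions give

$$\int Q=\int\sigma^m,\qquad\int\theta^2Q=\frac m4\,\varepsilon^2D(\mu).\tag{6}$$

In particular, $\Sigma\in L^1$.

*Proof.* Replacing $\mu$ by $\varepsilon^{-d}(x\mapsto x/\varepsilon)_\#\mu$ replaces $\sigma$ by $\sigma(\varepsilon\,\cdot)$ and reduces the statement to $\varepsilon=1$. Write $v=v[\mu]$ and $g=\sigma^{m/2}$. We construct one accurate stress and one nonnegative stress, and then glue them.

**Step 1: an auxiliary variable.** Choose $\beta>0$ such that

$$\omega(z)+\int_{|z|^2/2}^\infty(h^2+h'^2)\,ds\le Ce^{-3\beta|z|}.$$

Put $w(z)=e^{\beta|z|}$ and $\hat\sigma=w^{-1}*\mu$. Then $\sigma\le C\hat\sigma$ and $\hat\sigma\in L^1\cap L^\infty$.

For $s\ge0$, let $k_x,k'_x,h_x,h'_x$ denote the values of $k,k',h,h'$ at $s+|y-x|^2/2$. Let $\sigma_s(y)=\int k_x\,d\mu(x)$, which decreases from $\sigma(y)$ to $0$ as $s$ increases. Define

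$$a(y;x,x')=\int_0^\infty f''(\sigma_s)\,k'_xk'_{x'}\,ds,\qquad b(y;x)=-\int_0^\infty f''(\sigma_s)\,k_x\,\partial_s\sigma_s\,ds .$$

Both are nonnegative, $a$ is symmetric in $x,x'$, and

$$\int b(y;x)\,d\mu(x)=-\int_0^\infty m\sigma_s^{m-1}\partial_s\sigma_s\,ds=\sigma(y)^m.\tag{7}$$

Let $H_s(y)=\int(h_x^2+h_x'^2)\,w(x-y)^2\,d\mu(x)$. Then $\int_0^\infty H_s\,ds\le C\hat\sigma$. Since $k=h^2$, Cauchy–Schwarz gives

$$\int(k_x+|k_x'|)\,w(x-y)\,d\mu(x)\le C(\sigma_sH_s)^{1/2}.$$

As $\sigma_sf''(\sigma_s)\le C\hat\sigma^{m-1}$, it follows that

$$\iint a\,w(x-y)\,w(x'-y)\,d\mu(x)\,d\mu(x')+\int b\,w(x-y)\,d\mu(x)\le C\hat\sigma(y)^m.\tag{8}$$

Likewise, $|q|=2\sigma^{m/2-1}|\nabla g|$ and $(\omega w)*\mu\le C(\sigma\hat\sigma)^{1/2}$. Hence

$$|q|\,\big((\omega w)*\mu\big)\le C|\nabla g|\,\hat\sigma^{m/2}.\tag{9}$$

From now on, double and triple integrals are taken with respect to $dy\,d\mu(x)$ and $dy\,d\mu(x)\,d\mu(x')$. We claim that every $C^1$ vector field $\Psi(y,x)$ with $|\Psi|+|\nabla_y\Psi|\le C(1+|x-y|)$ satisfies

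$$-\iint\omega(y-x)\,q(y)\cdot\Psi=\iiint a\,(x-x')\cdot\Psi+\iint b\,\operatorname{div}_y\Psi.\tag{10}$$

To see this, let $p(y,s)=f'(\sigma_s(y)+\delta)$ with $0<\delta\le1$. Since $\nabla_yk_x=(y-x)k_x'$,

$$\begin{aligned}\partial_s(k_x\nabla_yp)-\nabla_y(k_x\partial_sp)&=k_x'\big(\nabla_yp-(y-x)\partial_sp\big)\\&=f''(\sigma_s+\delta)\int k_x'k_{x'}'\,(x-x')\,d\mu(x').\end{aligned}$$

Multiply by $\Psi$ and integrate in $s$, $y$ and $x$. This gives (10) with $f''(\cdot+\delta)$ in place of $f''$.

Now $f''(\sigma_s+\delta)\le C_\mu/\sigma_s$, so (8) and (9) with $m=1$ provide integrable majorants. Letting $\delta\to0$ proves (10).

**Step 2: two stresses.** For a matrix field $M\in C_c^\infty$, define the vector-valued line integral

$$M[y,x]=\int_0^1M\big(y+\tau(x-y)\big)(x-y)\,d\tau .$$

By (8) and (9), the following formulas define finite matrix-valued measures:

$$\langle\Pi_0,M\rangle=\int\sigma^m\operatorname{tr}M-\iint\omega(y-x)\,q(y)\cdot M[y,x],$$

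$$\langle\Pi_+,M\rangle=\frac12\iiint a\,(x-x')\cdot M[x',x].$$

The measure $\Pi_+$ is symmetric and nonnegative, because it is a superposition of the matrices $a\,(x-x')\otimes(x-x')$ placed along segments.

If $M=D\xi$, then $M[y,x]=\xi(x)-\xi(y)$. Since $\sigma q=\nabla\sigma^m$, we get $\langle\Pi_0,D\xi\rangle=\int v\cdot\xi\,d\mu$. That is,

$$v\mu=-\operatorname{div}\Pi_0.\tag{11}$$

Next apply (10) with $\Psi=M[y,x]$, symmetrize in $x,x'$, and use (7):

$$\begin{aligned}\langle\Pi_0-\Pi_+,M\rangle={}&\frac12\iiint a\,(x-x')\cdot\big(M[y,x]+M[x,x']+M[x',y]\big)\\&+\iint b\,\big(\operatorname{tr}M(y)+\operatorname{div}_yM[y,x]\big).\end{aligned}$$

Both brackets depend only on the curl $\mathcal R_{ijl}=\partial_lM_{ij}-\partial_jM_{il}$. Indeed, put $\ell=x-y$ and $\ell'=x'-y$. By Stokes' theorem, the $i$th component of the first bracket is

$$\ell_l\,\ell'_j\int_{\tau,\tau'\ge0,\ \tau+\tau'\le1}\mathcal R_{ijl}(y+\tau\ell+\tau'\ell')\,d\tau\,d\tau'.$$

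Differentiation and an integration by parts in $\tau$ show that the second bracket is

$$\ell_j\int_0^1(1-\tau)\,\mathcal R_{iji}(y+\tau\ell)\,d\tau .$$

These formulas define a finite tensor-valued measure $\Gamma$ with $\langle\Pi_0-\Pi_+,M\rangle=\int\partial_lM_{ij}\,d\Gamma_{ijl}$. Thus

$$(\Pi_+)_{ij}=(\Pi_0)_{ij}+\partial_l\Gamma_{ijl},\qquad\Gamma_{ijl}=-\Gamma_{ilj}.\tag{12}$$

The measure $\Gamma$ is a superposition of two kinds of pieces. The first has mass at most $Ca\,(|\ell|+|\ell'|)^3$ and lies on the triangle with vertices $y,x,x'$. The second has mass at most $Cb\,|\ell|$ and lies on the segment from $y$ to $x$.

**Step 3: mollification.** For $L\ge2/\beta$, let $\kappa^0$ be the probability density proportional to $\exp(-\sqrt{1+|z/L|^2})$, and let $\kappa=\kappa^0*\omega$. In Steps 3 and 4, all constants are independent of $L$. We have

$$|\nabla\kappa|\le\kappa/L,\qquad\kappa(z+\zeta)\le w(\zeta)^{1/2}\kappa(z),\qquad C^{-1}\kappa^0\le\kappa\le C\kappa^0 .$$

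Since $w^{-1}\le Cw^{-1}*\omega$, we have $\hat\sigma\le Cw^{-1}*\sigma$. Jensen's inequality gives $\hat\sigma^m\le Cw^{-1}*\sigma^m$. Also $\kappa*w^{-1}\le C\kappa$. Therefore $\kappa*\hat\sigma^m\le CQ$.

For $\zeta$ in the triangle above, $\kappa(z-\zeta)\le w(\ell)^{1/2}w(\ell')^{1/2}\kappa(z-y)$. On the segment, the factor $w(\ell)^{1/2}$ suffices. The remaining halves of the weights in (8) and (9) absorb the powers of $|\ell|$ and $|\ell'|$. Hence

$$\kappa*|\Gamma|\le CQ,\qquad|\kappa*\Pi_0-QI|\le C\,\kappa*\big(|\nabla g|\,\hat\sigma^{m/2}\big)\le C\theta Q.\tag{13}$$

The last inequality is Cauchy–Schwarz.

**Step 4: gluing.** Take a smooth function $\chi_0:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[4,\infty)$. Set $\chi=\chi_0(L^2\theta^2)$.

The smooth function $\theta^2$ is a quotient of convolutions of $\kappa$ with nonnegative functions. So $|\nabla\theta^2|\le2\theta^2/L$, and therefore $|\nabla\chi|\le C/L$. Define

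$$\Sigma_{ij}=\kappa*(\Pi_0)_{ij}+\partial_l\big(\chi\;\kappa*\Gamma_{ijl}\big).$$

The second term is divergence free by the antisymmetry of $\Gamma$. Thus (11) gives $\kappa*(v\mu)=-\operatorname{div}\Sigma$.

By (13), the second term is bounded by $CQ/L$. It vanishes where $\theta<1/L$. Consequently

$$|\Sigma-QI|\le C_1\theta Q\quad\text{everywhere},$$

with $C_1$ independent of $L$. Now fix $L=\max(2/\beta,2C_1)$.

- Where $\theta\le2/L$, we have $|\Sigma-QI|\le Q$, so $\Sigma+\Sigma^{\mathsf T}\ge0$.
- On the open set $\{\theta>2/L\}$, we have $\chi=1$. There (12) gives $\Sigma=\kappa*\Pi_+\ge0$.

**Step 5: comparison of $u^m$ and $Q$.** Fix a point $z$, evaluate $u,Q,\theta$ there, and let $\|\cdot\|$ be the norm of $L^2(\kappa(z-y)\,dy)$.

The density $\kappa^0$ is log-concave and comparable to $\kappa$. By (F4), there is a constant $\bar g\ge0$ with $\|g-\bar g\|\le C\theta\sqrt Q$. Since $\|g\|=\sqrt Q$, also $\|g-\sqrt Q\|\le C\theta\sqrt Q$. Hence

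$$\int|\sigma(y)^m-Q|\,\kappa^0(z-y)\,dy\le C\|g-\sqrt Q\|\,\|g+\sqrt Q\|\le C\theta Q .$$

Now $u=\kappa^0*\sigma$, and $|r-1|\le|r^m-1|$ for $r\ge0$. So $|u-Q^{1/m}|\le C\theta Q^{1/m}$. Jensen's inequality gives $u^m\le CQ$. Together these yield $|u^m-Q|\le C\theta Q$. ∎

## 4. Wasserstein stability

**Lemma 9.** Let $\varphi$ be convex and lower semicontinuous, and let $\Omega\neq\emptyset$ be the interior of its domain. Let $\Sigma\in L^1(\mathbb R^d)$ satisfy $\Sigma+\Sigma^{\mathsf T}\ge0$ and $\operatorname{div}\Sigma\in L^1(\mathbb R^d)$. Suppose that $\Sigma$ and $\operatorname{div}\Sigma$ vanish a.e. outside $\Omega$, and that $(|x|+|\nabla\varphi|)|\operatorname{div}\Sigma|\in L^1(\Omega)$. Then

$$-\int_\Omega(x-\nabla\varphi)\cdot\operatorname{div}\Sigma\le\int_\Omega\Sigma:(I-D^2\varphi),$$

where $D^2\varphi$ is the Alexandrov Hessian.

*Proof.* A cutoff argument gives $-\int x\cdot\operatorname{div}\Sigma=\int\operatorname{tr}\Sigma$. It remains to prove

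$$\int\Sigma:D^2\varphi\le-\int\nabla\varphi\cdot\operatorname{div}\Sigma .$$

If $\varphi$ is globally Lipschitz, equality holds for its mollifications. Their Hessians are nonnegative and converge a.e. to $D^2\varphi$. Fatou's lemma gives the inequality.

In general, apply this to the convex Lipschitz functions $\varphi_R(x)=\inf_y\{\varphi(y)+R|x-y|\}$, for large $R$. The function $\varphi_R$ agrees with $\varphi$ near each point of differentiability where $|\nabla\varphi|<R$. In particular, $|\nabla\varphi_R|\le|\nabla\varphi|$ a.e. in $\Omega$. Let $R\to\infty$, using Fatou's lemma on the left and dominated convergence on the right. ∎

**Proposition 10.** For any solution $\mu_t$ of (3), put

$$Y=\sup_{t\le T}W_2^2(\mu_t,\rho_t),\qquad Z=\varepsilon^2\int_0^TD(\mu_t)\,dt .$$

Then, with $C$ depending only on the quantities listed in Theorem 1,

$$Y\le C\big(W_2^2(\mu_0,\rho_0)+\varepsilon^2+Z\big),\tag{14}$$

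$$\int_0^T\!\!\int\sigma^m\le C(1+Y+Z).\tag{15}$$

*Proof.* Let $u_t=\kappa_\varepsilon*\mu_t$ and $W=W_2(u_t,\rho_t)$. The flux of $u$ is $\kappa_\varepsilon*((v-\nabla V)\mu)$. Its kinetic energy is bounded on $[0,T]$, by (4) and Jensen's inequality.

Fix a time at which (F1) and (F3) apply, and take $\Sigma$ from Proposition 8. Then

$$\frac12\frac d{dt}W^2\le-\int(x-\nabla\varphi)\cdot\operatorname{div}\Sigma-\int(y-\nabla\varphi^*)\cdot\nabla\rho^m+\mathcal V,\tag{16}$$

where the potential contributes

$$\mathcal V=-\int(x-\nabla\varphi)\cdot\big(\nabla V(x)-\nabla V(\nabla\varphi)\big)u+\int(x-\nabla\varphi)\cdot\big(u\nabla V-\kappa_\varepsilon*(\mu\nabla V)\big).$$

Since $\nabla V$ is Lipschitz and $\kappa$ has a finite second moment, Cauchy–Schwarz gives $\mathcal V\le CW^2+C\varepsilon W$.

Apply Lemma 9 to the pairs $(\varphi,\Sigma)$ and $(\varphi^*,\rho^mI)$. Its integrability hypotheses hold because $\int|\operatorname{div}\Sigma|^2/u$ and $\int|\nabla\rho^m|^2/\rho$ are finite. By (F2), the first two terms on the right of (16) sum to at most

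$$\int\Big(\Sigma:(I-A)+u^m(\det A)^{1-m}\operatorname{tr}(I-A^{-1})\Big).$$

We have $\operatorname{tr}(I-A^{-1})\le\min(d,\log\det A)$. The factor $(\det A)^{1-m}$ is at most $1$ when this minimum is positive, and at least $1$ when it is negative. So the integrand is at most

$$G:=\Sigma:(I-A)+u^m\min(d,\log\det A).$$

We claim that $G\le C\theta^2Q$ for every positive definite $A$. Fix a sufficiently small constant $\theta_1>0$.

*Good set: $\theta\le\theta_1$.* By (5), $u^m$ is comparable to $Q$, and $B=(\Sigma+\Sigma^{\mathsf T})/(2u^m)$ satisfies $|B-I|\le C\theta\le1/2$. The inequality $\log\det(B^{1/2}AB^{1/2})\le B:A-d$ gives

$$G\le u^m(\operatorname{tr}B-d-\log\det B)\le Cu^m|B-I|^2\le C\theta^2Q .$$

*Bad set: $\theta>\theta_1$.* Nonnegativity of the stress gives $\Sigma:A\ge0$. Therefore

$$G\le\operatorname{tr}\Sigma+d\,u^m\le C(1+\theta)Q\le C\theta^2Q .$$

This proves the claim. By (6),

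$$\frac d{dt}W^2\le C\big(W^2+\varepsilon^2+\varepsilon^2D(\mu_t)\big).$$

Grönwall's inequality and $W_2(u_t,\mu_t)\le C\varepsilon$ give (14).

For (15), the evenness of $\kappa$, together with (5) and (6), gives

$$\int x\cdot v\,d\mu=\int\operatorname{tr}\Sigma\ge\int(Q-C\theta Q)\ge\frac12\int\sigma^m-C\varepsilon^2D(\mu).$$

Insert this in $\frac12\frac d{dt}M_2(\mu_t)=\int x\cdot(v-\nabla V)\,d\mu_t$, integrate in time, and use $M_2(\mu_t)\le C(1+Y)$. ∎

## 5. Proofs of the convergence results

### Proof of Theorem 1

Take $\mathcal N$ from Lemma 6 and start outside it. The quantities $Y$ and $Z$ are finite, and

$$Z\le C\varepsilon^2(K+Y)+\varepsilon^2\int_0^TS\,dt.\tag{17}$$

Suppose first that $m\ge2$. Lemma 7 and (15) bound the last term by $C(1+Y+Z)/n$. For large $n$, this gives

$$Z\le C(K\varepsilon^2+n^{-1})+C(\varepsilon^2+n^{-1})Y .$$

Substitute in (14). For small $\varepsilon$ and large $n$, the multiple of $Y$ is absorbed on the left.

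Now let $1\le m<2$ and $R,R_0\ge1$. The probability density $\gamma_\varepsilon*\mu_t/\|\gamma\|_1$ lies at squared distance at most $C(Y+\varepsilon^2)$ from $\rho_t$. Chebyshev's inequality for an optimal coupling gives

$$\int_{|y|\ge R+R_0}\gamma_\varepsilon*\mu_t\le C\rho_t(\{|x|\ge R\})+C\,\frac{Y+\varepsilon^2}{R_0^2}.$$

Apply Lemma 7 with radius $R+R_0\le2RR_0$, and take the infimum over $R$. Since $n\ge1$, (17) becomes

$$Z\le CK\varepsilon^2+CR_0^d\,\alpha(n)+C(\varepsilon^2+R_0^{-2})Y .$$

Substitute in (14), fix $R_0$ large, and take $\varepsilon$ small. Again the multiple of $Y$ is absorbed. ∎

### Proof of Corollary 2

(a) Let $H=\int\rho_0\log^+\rho_0$ and $K=H+2$. The event

$$\Big\{X\in\mathcal N,\ \ \prod_i\rho_0(x_i)\le e^{N(H+1)}\Big\}$$

has probability at most $e^{-N}$. By the strong law of large numbers, almost surely the product bound holds for all large $N$, and $W_2(\mu_0,\rho_0)\to0$. By Borel–Cantelli, almost surely $X\notin\mathcal N$ for all large $N$. Apply Theorem 1.

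(b) Take $K=1+\log^+\|\rho_0\|_\infty$, so that $\mathbb P(X\in\mathcal N)\le e^{-N}$. For $m>1$, finite speed of propagation [14] gives $\alpha(n)\le C/n$. For $m=1$, the solution has Gaussian tails, and $R=C\sqrt{\log n}$ gives $\alpha(n)\le C(\log n)^{d/2}/n$.

(c) The initial law has density at most $e^{dN/\varepsilon}$. Take $K=1+d/\varepsilon$. Then $\mathbb P(X\in\mathcal N)\le e^{-N}$ and $K\varepsilon^2\to0$. Conclude by Borel–Cantelli and Theorem 1. ∎

### Proof of Theorem 3

The function $p=f'(\sigma)$ is continuous on $[0,T]\times\mathbb R^d$. It is bounded if $m>1$. If $m=1$, it grows at most quadratically, by the lower bound on $\omega$.

Integrating by parts with $f'(\sigma+\delta)$ and letting $\delta\to0$ gives

$$v=-\nabla\omega_\varepsilon*p\quad\mu_t\text{-a.e.},\qquad-\int p\,\Delta\sigma=D(\mu_t).$$

This version of $v$ and its spatial derivative are continuous and grow at most quadratically. Also $\int\operatorname{div}v\,d\mu_t=D(\mu_t)$.

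A solution of a continuity equation whose velocity is locally Lipschitz and integrable against the solution is transported by the characteristics [3, Proposition 8.1.8]. So the flow $\Phi_t$ of $v-\nabla V$ exists up to time $T$ on an open set of full $\rho_0$-measure, and $\mu_t=(\Phi_t)_\#\rho_0$.

Let $J_T$ be the Jacobian of $\Phi_T$. Since $\Phi_T$ is injective, $\int e^{-\pi|\Phi_T|^2}J_T\le1$. By Jensen's inequality,

$$\int\rho_0\log\frac{e^{-\pi|\Phi_T|^2}J_T}{\rho_0}\le0 .$$

Using $\log J_T=\int_0^T(\operatorname{div}v-\Delta V)(\Phi_t)\,dt$, we obtain

$$\int_0^TD(\mu_t)\,dt\le\int\rho_0\log\rho_0+\pi M_2(\mu_T)+T\|\Delta V\|_\infty .$$

Thus $Z\le C\varepsilon^2(1+Y)$. For small $\varepsilon$, (14) gives $Y\le C\varepsilon^2$. ∎

## 6. Proof of Theorem 4

**(a)** Let $\mathcal E(X)=\int\sigma\log\sigma$. The fields $v_i^\delta$ of Lemma 5 equal $-N\nabla_{x_i}\int(f(\sigma+\delta)-f(\delta))$. These energies decrease to $\mathcal E$ as $\delta\downarrow0$. So (2) reads $\dot X=-N\nabla\mathcal E$, and $\frac d{dt}\mathcal E=-\frac1N\sum_i|\dot x_i|^2$. By Cauchy–Schwarz on dyadic time intervals,

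$$\sum_{j\ge0}2^{-j}W_2^2(\mu_{2^{j+1}},\mu_{2^j})\le\mathcal E(X(0))-\inf\mathcal E.\tag{18}$$

Since $\sigma\ge\omega_i/N$ for each $i$, we have $\inf\mathcal E\ge\int\omega\log\omega-\log n$. Jensen's inequality and independence give

$$\mathbb E\,\mathcal E(X(0))\le\log\mathbb E\int(\omega_\varepsilon*\mu_0)^2\le\log\big(\|\rho_0\|_\infty+\|\omega\|_2^2/n\big).$$

So the left side of (18) has expectation at most

$$\log\big(n\|\rho_0\|_\infty+\|\omega\|_2^2\big)-\int\omega\log\omega ,$$

which is bounded along a subsequence.

If $\mu_t\to\rho_t$ in probability for every $t$, Fatou's lemma would give $\sum_j2^{-j}W_2^2(\rho_{2^{j+1}},\rho_{2^j})<\infty$. But

$$W_2(\rho_{2t},\rho_t)\ge\sqrt{M_2(\rho_0)+4dt}-\sqrt{M_2(\rho_0)+2dt},$$

so the terms of this series do not tend to zero. This is a contradiction.

**(b)** Let $U(t,x)$, $0\le t\le1$, be a time-shifted Barenblatt solution of mass one [14]. It is bounded, and its support is a strictly expanding ball. After a translation, the support stays in an open cube $(0,r)^d$. For a positive integer $P$, set

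$$\rho_t(x)=\sum_{j\in\{0,\dots,P-1\}^d}U(P^2t,\,Px-rj),\qquad0\le t\le t_*:=P^{-2}.$$

The summands have disjoint supports. So this is the solution of (1) with initial datum $\rho_0$. It has mass one, is bounded by $\|U\|_\infty$, and is supported in $[0,r]^d$.

At time $t_*$, a fixed fraction of the mass lies at distance at least $c/P$ from the initial support. Hence $W_2(\rho_{t_*},\rho_0)\ge c_1/P$.

Let $\mu_t$ solve (3) with the same initial datum. The formula $v=-\nabla\omega_\varepsilon*f'(\sigma)$ gives

$$\|v\|_\infty\le C\varepsilon^{-1}\|\mu_t\|_\infty^{m-1},\qquad\|\operatorname{div}v\|_\infty\le C\varepsilon^{-2}\|\mu_t\|_\infty^{m-1}.$$

Integrating along characteristics shows that $\|\mu_t\|_\infty\le2\|U\|_\infty$ for $t\le c\varepsilon^2$. On that interval, $W_2(\mu_t,\rho_0)\le Ct/\varepsilon$.

Choose $P=\lceil\Lambda/\varepsilon\rceil$, with $\Lambda$ a large constant. For small $\varepsilon$ we have $t_*\le\min(T,c\varepsilon^2)$, and

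$$W_2(\mu_{t_*},\rho_{t_*})\ge\frac{c_1-C/\Lambda}{P}\ge c'\varepsilon .\qquad∎$$
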